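\documentclass{article}
\usepackage{amssymb,amsmath}

\def\RR{\mathbb{R}}
\def\CC{\mathbb{C}}
\def\ZZ{\mathbb{Z}}
\def\DD{\mathbb{D}}
\def\PP{\mathbb{P}}
\def\cD{\mathcal{D}}
\def\cQ{\mathcal{Q}}
\def\tr{\mathop{\rm tr}\nolimits}
\def\Fl{\mathop{\rm Fl}\nolimits}
\def\Hom{\mathop{\rm Hom}\nolimits}
\def\wX{\widetilde{X}}
\newcommand{\pf}{\noindent\underline{\sl Pf} \; }
\newcommand{\qed}{\hfill$\Box$\medskip}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\title{Ends of infinite volume and the topology of K\"ahler manifolds with weakly pseudoconvex boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $K$ be a complete K\"ahler manifold whose boundary, possibly empty or non-compact, has Levi form of non-negative trace.
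Let $e$ be the number of ends that have infinite volume or meet the boundary, each compact boundary component counting as an end.
With no assumption on curvature, injectivity radius or parabolicity, we prove that $\pi_1(K)$ maps onto the free group of rank $e-1$; this rank is optimal.
If $e\ge2$ the boundary is Levi-flat.
If $e\ge3$ the interior maps holomorphically onto a Riemann surface, and almost every fiber is connected and of finite volume.
The last two statements also hold for filtered ends.
As a consequence, one compact boundary component that is not Levi-flat forces $K$ to have finite volume.
This extends Burns' theorem on geometric finiteness of ball quotients to complex dimension 2.
\end{abstract}

\section{Introduction}

Pluriharmonic functions turn information about the ends of a K\"ahler manifold into information about its topology.
Weber \cite{We} applied this principle to manifolds with $n$ non-parabolic ends and $l$ compact boundary components, each having a plurisubharmonic defining function.
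Under a uniformity condition on these functions, he showed that $b^1\ge l-1$, that $b^1\ge l$ when $n\ge1$, and that when $l+n\ge2$ every boundary component is Levi-flat and has $b^1\ge1$.
For manifolds without boundary, Napier and Ramachandran \cite{NR1} \cite{NR3} also treat parabolic ends, at the price of a geometric hypothesis on every end.
Here we show that an end contributes as soon as its volume is infinite, whatever the other ends look like.

Our standing hypothesis is:
\begin{itemize}
\item[$(*)$] $(K,J,\omega)$ is a connected K\"ahler manifold-with-boundary of complex dimension $m\ge2$, complete as a metric space.
The boundary is smooth, may be empty or non-compact, and the trace $H_b$ of its Levi form is non-negative.
\end{itemize}
Every weakly pseudoconvex boundary has $H_b\ge0$.
We write $X=K\setminus\partial K$ and $G=\pi_1(K)$.

If $C\subset X$ is compact, call a component $E$ of $K\setminus C$ a {\it large end} of $C$ if it has infinite volume or meets $\partial K$.
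Let $H_E\subset G$ be the image of $\pi_1(E)$, and put
\[
e(C)=\#\{\mbox{large ends of }C\},\qquad
\tilde e(C)=\sum_{E\ {\rm large}}[G:H_E].
\]
Thus $\tilde e(C)$ counts the components lying over large ends in the universal cover; these are the {\it filtered} large ends.
A {\it core} is a compact connected smooth domain $C\subset X$.
Every compact subset of $X$ lies in a core.
The complement of a core has finitely many components, so neither count drops on passing to a larger core.
Let $e\le\tilde e$ be the suprema of $e(C)$ and $\tilde e(C)$ over all cores.

A collar of a compact boundary component is a large end, and a non-parabolic end has infinite volume.
So in the setting of \cite{We}, where completeness is tacitly used, we have $e\ge l+n$.
Parabolic ends of infinite volume add to the count.

Everything rests on the following existence statement.
\begin{proposition}[cf. Proposition \ref{PropPluri}] \label{PropIntro}
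Assume $(*)$, and let $E^+\ne E^-$ be large ends of a compact set.
There is a pluriharmonic function on $K$, locally constant on $\partial K$, with flux $\pm1$ through $E^\pm$ and flux $0$ through the other ends.
\end{proposition}
Our main results are these.
\begin{theorem} \label{ThmFree}
Assume $(*)$ and $1\le e\le\infty$.
Then $\pi_1(K)$ maps onto the free group of rank $e-1$.
Both $b^1(K)$ and $b^{1,0}(K)$ are at least $e-1$.
\end{theorem}
\begin{theorem} \label{ThmBoundary}
Assume $(*)$, and let $C$ be a core with $\tilde e(C)\ge2$.
Then every large end $E$ of $C$ has $b^1(E)\ge1$.
Every boundary component has a pluriharmonic defining function, hence is Levi-flat, and every compact one fibers over the circle.
\end{theorem}
\begin{theorem} \label{ThmFibration}
Assume $(*)$ and $\tilde e\ge3$.
There is a holomorphic map $\Phi$ of $X$ onto a non-compact Riemann surface $S$, almost every fiber of which is smooth, connected and of finite volume.
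Moreover $S=\DD/\Gamma$, where the Fuchsian group $\Gamma$ is a quotient of $\pi_1(K)$, is not virtually cyclic, and has $\dim\Hom(\Gamma,\RR)\ge e-1$.
\end{theorem}
Section \ref{SecExamples} shows that the obvious further strengthenings are false.
The rank $e-1$ cannot be raised, ends of finite volume cannot be counted, $\Phi$ need not have any compact fiber, and ``K\"ahler'' cannot be replaced by ``Hermitian.''

The idea behind Proposition \ref{PropIntro} is short.
Under $(*)$, a function $u$ of finite energy that is locally constant on the boundary satisfies $\|dd^cu\|_{L^2}\le\|\triangle u\|_{L^2}$.
Spread a unit charge over a set of volume $V$ far out in $E^+$, do the same with the opposite charge in $E^-$, and let $u$ be the potential.
Its flux is $1$, while $\|\triangle u\|^2_{L^2}=2/V$.
As $V\to\infty$ we obtain a pluriharmonic function with flux $1$.
The limit may have infinite energy, but we never need to control its growth.

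We give two applications.
\begin{corollary} \label{CorVolume}
Assume $(*)$.
\begin{itemize}
\item[(a)] If $L$ is a compact boundary component that is not Levi-flat, or has $b^1(L)=0$, then $\partial K=L$, the volume of $K$ is finite, and $\pi_1(L)\to\pi_1(K)$ is onto.
\item[(b)] If $E$ is a large end of a core and $b^1(E)=0$, then $K\setminus E$ has finite volume and misses $\partial K$, and $\pi_1(E)\to\pi_1(K)$ is onto.
In particular, if $K$ has an ALE end, then $\pi_1(K)$ is finite and the volume outside that end is finite.
\end{itemize}
\end{corollary}
\pf In (a), take a collar $L\times[0,2]$ and put $C=L\times[1,2]$ and $E=L\times[0,1)$.
In both cases Theorem \ref{ThmBoundary} forces $\tilde e(C)=1$.
So $H_E=G$, and the finitely many other components of $K\setminus C$ have finite volume and miss $\partial K$.
\qed

A torsion-free discrete group $\Lambda\subset PU(m,1)$ is {\it geometrically finite} if the unit neighborhood of the convex core of $\mathbb{B}^m/\Lambda$ has finite volume \cite{Bo} \cite{Ka}.
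Let $\Omega\subset\partial\mathbb{B}^m$ be its domain of discontinuity.
\begin{corollary} \label{CorBurns}
If $m\ge2$ and $\Omega/\Lambda$ has a compact component $L$, then $\Omega/\Lambda=L$ and $\Lambda$ is geometrically finite.
\end{corollary}
\pf The manifold $\overline M=(\mathbb{B}^m\cup\Omega)/\Lambda$ has strongly pseudoconvex boundary.
Remove a thin collar of $L$ from $\mathbb{B}^m/\Lambda$.
With the complex hyperbolic metric, what remains is a manifold $K$ satisfying $(*)$ whose boundary is compact and strongly pseudoconvex.
By Corollary \ref{CorVolume} it has finite volume.
Every neighborhood of a point of $\partial\overline M$ has infinite volume, so $\partial\overline M=L$.
The convex hull of the limit set, and hence its unit neighborhood, accumulates on $\partial\mathbb{B}^m$ only at the limit set \cite{An}.
So the unit neighborhood of the convex core lies in $K$ if the collar is thin enough.
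\qed

{\bf Remark.}
For $m\ge3$, Corollary \ref{CorBurns} is a theorem of Burns; see \cite[Theorem 4.2]{NR2}.
That paper also proves finiteness of the volume away from a strongly pseudoconvex end, for Hermitian manifolds with $m\ge3$ and Ricci curvature bounded above by a negative constant.
For $m=2$ the connectedness of $\Omega/\Lambda$ was known \cite{NR1}, and Kapovich \cite[Theorem 9.6]{Ka} treats quotients with injectivity radius bounded below.
We know of no earlier proof of geometric finiteness for $m=2$ without that assumption.
In the situations of Corollary \ref{CorVolume}, the conclusions in \cite{We} are that the remaining ends are parabolic and, for an ALE end or finite $\pi_1(L)$, that $b^1(K)=0$.

{\bf Remark.}
The closest predecessor of Theorem \ref{ThmFibration} is \cite[Theorem 3.1]{NR3}, which builds on Gromov \cite{Gr}, Li \cite{Li}, \cite{NR1}, and Delzant--Gromov \cite{DG}.
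It gives a {\it proper} map onto a Riemann surface when there are three filtered ends and {\it every} end is special.
An end is special if it has bounded geometry, or is weakly 1-complete, or the Green's function vanishes at infinity along it, or it is parabolic with lower bounds on the Ricci curvature and the volume of balls.
Theorem \ref{ThmFibration} asks only for infinite volume, and only of the ends being counted.
Properness is then lost, by Example 3.

{\bf Remark.}
Several ingredients are known.
The inequality $\|dd^cu\|\le\|\triangle u\|$ goes back to Grauert--Riemenschneider \cite{GR} on compact manifolds with boundary; see also Wang \cite{Wa}, and Ohsawa \cite{Oh} for pseudoconvex domains that are not Levi-flat.
Its use on complete manifolds, through Gaffney's cutoffs \cite{Ga}, is the basis of \cite{Gr} and \cite{Li}.
Harmonic functions with prescribed flux are classical \cite{RS} \cite{LT}.
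Lemma \ref{LemCup} is a variant of Gromov's cup product lemma in the form given in \cite{NR4}, which also contains the coarea argument of Step 3 in Section \ref{SecFibration}.
Lemma \ref{LemBase} is a case of Stein's theory of analytic decompositions \cite{St}, proved here by valuations in the spirit of Royden \cite{Ro}.

{\bf Organization.}
Section \ref{SecRiem} is purely Riemannian and constructs harmonic functions with prescribed flux.
Section \ref{SecPluri} shows that they are pluriharmonic and proves Theorem \ref{ThmBoundary}.
Section \ref{SecFibration} proves Theorems \ref{ThmFibration} and \ref{ThmFree}, and Section \ref{SecExamples} contains the examples.

\section{Large ends of Riemannian manifolds} \label{SecRiem}

In this section $K$ is any connected Riemannian manifold with smooth, possibly empty, boundary.
We write $\|\cdot\|$ for the $L^2$ norm.
Local function spaces on $K$ are understood up to the boundary.

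Let $\cD$ consist of those $u\in W^{1,2}_{loc}(K)$ with $\|du\|<\infty$ whose trace on each boundary component is constant.
It is stable under truncation.
By the Poincar\'e inequality on compact domains, $\cD/\RR$ is a Hilbert space with norm $\|du\|$.
A {\it source} is a functional on $\cD$ of one of two kinds:
\begin{itemize}
\item $\mu(v)=\int fv$, where the {\it density} $f\ge0$ is bounded, measurable, compactly supported, and has integral $1$;
\item $\mu(v)=v|_L$ for a boundary component $L$, in which case we put $f=0$.
\end{itemize}
The difference of two sources $\mu^\pm$ is a bounded functional on $\cD/\RR$.
So there is $u\in\cD$, the {\it potential} of $(\mu^+,\mu^-)$, with
\begin{equation} \label{EqPotential}
\int\langle du,dv\rangle=\mu^+(v)-\mu^-(v)\qquad\mbox{for all }v\in\cD.
\end{equation}
We fix a source $\mu_0$ and normalize all potentials by $\mu_0(u)=0$.
Since $\triangle u=f^--f^+$, we have $u\in W^{2,p}_{loc}(K)$ for all $p<\infty$, and $u$ is smooth if the densities are.

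\begin{lemma} \label{LemPotential}
Let $u$ be the potential of $(\mu^+,\mu^-)$.
\begin{itemize}
\item[(a)] $u$ is bounded. If $\mu^+$ is evaluation on $L$, then $u\le u|_L$.
\item[(b)] $\int_{\{a<u<b\}}|du|^2\le b-a$ whenever $a<b$.
\item[(c)] For each compact $B\subset K$ and each boundary component $L$, the numbers $\int_B|u|$ and $u|_L$ are bounded independently of $\mu^\pm$.
\end{itemize}
\end{lemma}
\pf (a) Let $M$ be the maximum of $u$ on the support of $f^+$, or $M=u|_L$ if $\mu^+$ is evaluation on $L$.
For $v=(u-M)_+$, (\ref{EqPotential}) gives $\|dv\|^2=-\mu^-(v)\le0$, so $v=0$.
The lower bound is symmetric.

(b) Use $v=\min(\max(u,a),b)$ in (\ref{EqPotential}).

(c) Let $\mu$ be any source, and $w$ the potential of $(\mu,\mu_0)$.
Then
\[
\mu(u)=\int\langle dw,du\rangle=\mu^+(w)-\mu^-(w),
\]
so $|\mu(u)|\le\sup w-\inf w$.
This bound is finite by (a), and does not involve $\mu^\pm$.
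It controls $u|_L$.
It also controls $\int\phi u$ for each fixed $\phi\in L^\infty(B)$, since $\phi$ is a linear combination of two densities.
The uniform boundedness principle now bounds $\int_B|u|$.
\qed

Let $C\subset X$ be compact and $E$ a component of $K\setminus C$.
Write $\partial E=\overline E\setminus E$, a compact subset of $C$.
Choose a smooth function $\chi_E$ that agrees with the indicator of $E$ outside a compact subset of $X$.
The {\it flux} of a harmonic function $h$ through $E$ is
\[
\Fl_E(h)=\int\langle dh,d\chi_E\rangle .
\]
It does not depend on the choice of $\chi_E$.

\begin{proposition} \label{PropHarmonic}
Let $E^+\ne E^-$ be large ends of $C$.
There are smooth $u_k\in\cD$ with $\|\triangle u_k\|\to0$ that converge in $C^\infty_{loc}(K)$ to a harmonic function $h$ such that:
\begin{itemize}
\item[(a)] $\Fl_{E^\pm}(h)=\pm1$, and the flux through every other component is $0$;
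\item[(b)] $\int_{\{a<h<b\}}|dh|^2\le b-a$ whenever $a<b$;
\item[(c)] $\sup_{K\setminus E^+}h<\sup_Kh$.
\end{itemize}
Given a boundary component $L\subset E^+$, we may also arrange that $h\le h|_L$.
\end{proposition}
\pf If $E^\pm$ meets $\partial K$, let $\mu_k^\pm$ be evaluation on a fixed boundary component in $E^\pm$, using $L$ if it is given.
Otherwise $E^\pm$ has infinite volume, and retains it after a compact set is removed.
In that case choose smooth densities $f_k^\pm\le1/k$ whose supports lie in $E^\pm$ and leave every compact set.
Then $\|f_k^\pm\|^2\le1/k$.
Let $u_k$ be the potential of $(\mu_k^+,\mu_k^-)$, so that $\|\triangle u_k\|\to0$.

On any compact set, $u_k$ is harmonic for large $k$, and is locally constant along $\partial K$.
By Lemma \ref{LemPotential}(c) and elliptic estimates, a subsequence converges in $C^\infty_{loc}(K)$ to a harmonic function $h$.
Taking $v=\chi_E$ in (\ref{EqPotential}) gives (a).
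Lemma \ref{LemPotential}(b) and Fatou's lemma give (b), and Lemma \ref{LemPotential}(a) gives the last assertion.

For (c), let $M_k=\max_{\partial E^+}u_k$.
Let $v$ equal $(u_k-M_k)_+$ on $K\setminus E^+$ and $0$ on $E^+$.
Then $v\in\cD$ and $\|dv\|^2=-\mu_k^-(v)\le0$, so $v=0$.
In the limit, $h\le\max_{\partial E^+}h$ on $K\setminus E^+$.
By (a), $h$ is not constant, so it does not attain its supremum on $\partial E^+\subset X$.
\qed

\section{Pluriharmonic functions with prescribed flux} \label{SecPluri}

From now on we assume $(*)$.
Put $d^c=\sqrt{-1}(\bar\partial-\partial)$.
If a real $(1,1)$-form $\beta$ has eigenvalues $\lambda_j$ with respect to $\omega$, write $\tr\beta=\sum\lambda_j$ and $|\beta|^2=\sum\lambda_j^2$.
Then $\tr dd^cu=\triangle u$, and
\begin{align}
\beta\wedge\beta\wedge\frac{\omega^{m-2}}{(m-2)!}&=\left((\tr\beta)^2-|\beta|^2\right)dV, \label{EqSquare}\\
dv\wedge d^cu\wedge\frac{\omega^{m-1}}{(m-1)!}&=\langle du,dv\rangle\,dV. \label{EqStar}
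\end{align}
We normalize $H_b$ as the trace of $dd^c\rho$ on the complex tangent spaces of $\partial K$, where $\rho\le0$ is a defining function with $|d\rho|=1$ on $\partial K$.
Completeness provides compactly supported Lipschitz functions $0\le\chi_r\le1$ that increase to $1$ as $r\to\infty$ and have $|d\chi_r|\le1/r$.

The second case of the next lemma is needed only at the end of the proof of Theorem \ref{ThmFibration}.
\begin{lemma} \label{LemHodge}
Let $u\in\cD$. Suppose either that $u$ is smooth and $T=0$, or that $\partial K=\emptyset$, $u\in W^{2,2}_{loc}$, and $T$ is a closed real $(1,1)$-form in $L^2$ with $T\wedge T=0$.
Then
\[
\|dd^cu-T\|\le\|\triangle u-\tr T\|.
\]
\end{lemma}
\pf Put $\beta=dd^cu-T$, so that $\beta\wedge\beta=d\left(d^cu\wedge(\beta-T)\right)$.
In the second case this holds distributionally, as one sees by smoothing $u$.

Along $\partial K$ we have $du=\lambda\,d\rho$ for a function $\lambda$, because $u$ is locally constant there.
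So $d^cu$ pulls back to $\lambda\,d^c\rho$ on $\partial K$, and $d^cu\wedge dd^cu$ pulls back to $\lambda^2d^c\rho\wedge dd^c\rho$.
By (\ref{EqSquare}) and Stokes' theorem,
\[
\int\chi_r^2\left((\tr\beta)^2-|\beta|^2\right)
=\int_{\partial K}\chi_r^2\lambda^2H_b
-2\int\chi_r\,d\chi_r\wedge d^cu\wedge(\beta-T)\wedge\frac{\omega^{m-2}}{(m-2)!}.
\]
Since $H_b\ge0$, we get, with $c$ depending only on $m$,
\[
\|\chi_r\beta\|^2\le\|\tr\beta\|^2+\frac cr\,\|du\|\left(\|\chi_r\beta\|+\|T\|\right).
\]
If $\|\tr\beta\|$ is finite, this bounds $\|\chi_r\beta\|$ uniformly, and we let $r\to\infty$.
\qed

\begin{proposition} \label{PropPluri}
The function $h$ of Proposition \ref{PropHarmonic} is pluriharmonic.
If $E_0,\dots,E_s$ are distinct large ends of $C$, and $h_i$ is the function belonging to $(E^+,E^-)=(E_i,E_0)$, then the classes $[d^ch_1],\dots,[d^ch_s]$ are linearly independent in $H^1(K;\RR)$.
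\end{proposition}
\pf By Lemma \ref{LemHodge}, $\|dd^cu_k\|\le\|\triangle u_k\|\to0$, so $dd^ch=0$.
By (\ref{EqStar}),
\[
\Fl_E(h)=\int d\chi_E\wedge d^ch\wedge\frac{\omega^{m-1}}{(m-1)!}.
\]
The form $d\chi_E\wedge\omega^{m-1}$ is closed and compactly supported in $X$, so the right side is a linear function of the class $[d^ch]$.
Finally, $\Fl_{E_j}(h_i)=\delta_{ij}$ for $1\le i,j\le s$.
\qed

To use filtered ends we pass to coverings, which again satisfy $(*)$.
Let $E$ be a large end of a core, and let $K_E\to K$ be the covering with group $H_E$.
Then $\overline E$ lifts homeomorphically to a closed subset of $K_E$, and we identify it with this lift.

\begin{lemma} \label{LemDistinguish}
Let $C$ be a core with $\tilde e(C)\ge2$, and $E$ a large end of $C$.
There is a pluriharmonic function $h_E$ on $K_E$ satisfying Proposition \ref{PropHarmonic}(b), such that $d^ch_E$ is not exact and
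\[
\emptyset\ne\{h_E>0\}\subset\{h_E\ge0\}\subset E.
\]
Given a boundary component $L\subset E$, we may arrange that $h_E$ is constant on $L$ and attains its maximum there.
\end{lemma}
\pf In $K_E$, the set $E$ is a large end of the compact set $\partial E$.
Either $C$ has a second large end, or $K_E\to K$ has degree greater than $1$.
In both cases $K_E$ contains a connected covering of a large end of $C$ that is disjoint from $\overline E$.
It lies in a second large end $E^-$ of $\partial E$.
Apply Propositions \ref{PropHarmonic} and \ref{PropPluri} with $E^+=E$, and subtract a constant strictly between the two suprema in Proposition \ref{PropHarmonic}(c).
\qed

Note that $\{h_E\ge0\}$ is also closed as a subset of $K$.
So a function or form on $E$ that is supported there extends by zero to $K$.

\medskip
\noindent\underline{\sl Proof of Theorem \ref{ThmBoundary}} \;
Since $\pi_1(E)\to\pi_1(K_E)$ is onto, $d^ch_E$ has a non-zero period on $E$.
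Hence $b^1(E)\ge1$.
Any boundary component $L$ lies in some large end $E$; choose $h_E$ maximal on $L$.
By the Hopf lemma $dh_E\ne0$ along $L$, so $h_E-h_E|_L$ is a pluriharmonic defining function.
The restriction of $d^ch_E$ to $L$ is closed and nowhere zero.
A closed manifold carrying such a 1-form fibers over the circle \cite{Ti}.
\qed

\section{Maps onto Riemann surfaces} \label{SecFibration}

Fix a core $C$ with $\tilde e(C)\ge3$.
We shall enlarge the metric several times by adding closed non-negative $(1,1)$-forms.
This is harmless: infinite volume persists, and a fiber of finite volume for the larger metric has finite volume for the original one.

First we dispose of the boundary.
For each boundary component $L_j$, let $h_j$ be a function from Lemma \ref{LemDistinguish} with maximum $m_j>0$ on $L_j$.
It is less than $m_j$ at interior points.
Take a smooth $\eta_j\ge0$ on $(-\infty,m_j)$ that vanishes for $t\le0$ and equals $(m_j-t)^{-2}$ near $m_j$.
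For small enough $\epsilon_j>0$, the series
\[
\omega+\sum_j\epsilon_j\,\eta_j(h_j)\,dh_j\wedge d^ch_j
\]
converges in $C^\infty_{loc}(X)$ to a K\"ahler form.
Near $L_j$ the function $\log(m_j-h_j)$ has bounded gradient in this metric, so the metric is complete on $X$.
Since $dh_j\ne0$ on $L_j$, it has infinite volume near $L_j$.
So large ends remain large, and we may assume $K=X$.
Let $\wX$ be the universal cover.

Next, fix one large end $E_*$ of $C$ and its function $h_*=h_{E_*}$.
Let $\theta$ be the pull-back of $\partial h_*$ to $\wX$.
Take a smooth $\psi:\RR\to\RR$ with $\psi(t)=0$ for $t\le0$ and $\psi''(t)>0$ for $t>0$.
Put $\varphi=\psi(h_*)$ on $E_*$ and $\varphi=0$ elsewhere.
Then $\varphi$ is smooth and plurisubharmonic on $X$, and $d\varphi\wedge d^c\varphi$ is closed.
Adding this form to $\omega$, we may assume
\[
|d\varphi|\le1 .
\]
This inequality survives any further enlargement, and hence so does the next lemma.

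\begin{lemma} \label{LemCup}
Let $X'\to X$ be a connected covering.
Let $u:X'\to[-\infty,\infty)$ be continuous, with $\{u=-\infty\}$ empty or an analytic hypersurface, and pluriharmonic where it is finite.
Suppose $\int_{\{a<u<b\}}|du|^2<\infty$ for all real $a<b$.
Then every pull-back of $u$ to $\wX$ satisfies $\partial u\wedge\theta=0$.
\end{lemma}
\pf Let $0\le\eta\in C_c^\infty(\RR)$.
The form $R=\eta(u)\,du\wedge d^cu$ on $X'$ is smooth, closed, non-negative and integrable.
Pulling $\varphi$ back to $X'$, we have
\[
0\le\int\chi_r\,dd^c\varphi\wedge R\wedge\omega^{m-2}
=-\int d\chi_r\wedge d^c\varphi\wedge R\wedge\omega^{m-2}\le\frac cr\int|R|.
\]
Letting $r\to\infty$ shows $dd^c\varphi\wedge R\wedge\omega^{m-2}=0$.
On the open set $\{h_*>0\}\subset\wX$, this form is a positive multiple of $\eta(u)|\partial u\wedge\theta|^2dV$.
As $\eta$ is arbitrary, the holomorphic form $\partial u\wedge\theta$ vanishes on an open set, and hence identically.
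\qed

\begin{lemma} \label{LemBase}
Let $F$ be a non-constant holomorphic function on a simply connected complex manifold $M$.
Let $\cQ$ be the field of meromorphic functions $f$ with $df\wedge dF=0$.
There is an open holomorphic map $\pi$ of $M$ onto $\Sigma=\CC$ or $\DD$ such that $\cQ$ consists of the pull-backs of the meromorphic functions on $\Sigma$.
Every automorphism of $M$ that preserves $\cQ$ descends to $\Sigma$.
\end{lemma}
\pf If $f\in\cQ$ is non-constant, $F$ is constant on each irreducible component of each level of $f$.
If $x$ were a point of indeterminacy of $f$, then $\{F=F(x)\}$ would contain infinitely many hypersurface germs at $x$, which is impossible.
So the elements of $\cQ$ are holomorphic maps to $\PP^1$.
Write $x\sim y$ if $f(x)=f(y)$ for all $f\in\cQ$, and let $\pi:M\to\Sigma$ be the quotient map.
The space $\Sigma$ is Hausdorff.

Fix $x$, and a holomorphic disc through $x$ on which $F$ is not constant.
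Near points where $dF\ne0$, the elements of $\cQ$ are functions of $F$.
Hence they are determined by their restrictions to the disc.
Their orders at $x$ along the disc form a group $k\ZZ$ with $k>0$.
Take $t\in\cQ$ of order $k$, and shrink and reparametrize the disc so that $t=\zeta^k$ on $|\zeta|<r$.
By subtracting multiples of powers of $t$ in turn, we see that the Laurent series of any $f\in\cQ$ on the disc involves only powers of $\zeta^k$.
So $f=\phi_f(t)$ on the disc, with $\phi_f$ meromorphic on $|t|<r^k$.
The same identity then holds on the component $U$ of $\{|t|<r^k\}$ containing $x$.
Thus $t$ maps $\pi(U)$ bijectively onto a disc.

The function $t$ generates the maximal ideal of the ring $\{f\in\cQ:f(x)\ne\infty\}$.
This ring and evaluation at $x$ determine the Laurent series of each $\phi_f$.
So at any $y\sim x$ we may use the same $t$, and we obtain the same germs $\phi_f$.
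Since $t$ is an open map, it follows that $\pi$ is open, and that the maps $t:\pi(U)\to\CC$ are holomorphically compatible charts.
The assertions about $\cQ$ and automorphisms are now clear.

As $F$ descends to $\Sigma$, this surface is not compact, and its universal cover is $\CC$ or $\DD$.
A lift of $\pi$ to that cover belongs to $\cQ$, so it descends to a section of the covering.
Hence $\Sigma$ is simply connected.
\qed

\noindent\underline{\sl Proof of Theorem \ref{ThmFibration}} \;
Choose three distinct components $\widetilde E_1,\widetilde E_2,\widetilde E_3$ of the preimage in $\wX$ of the large ends of $C$.
Let $H_i\subset G$ be their stabilizers.
Lemma \ref{LemDistinguish}, for the present metric, gives $H_i$-invariant pluriharmonic functions $h_i$ on $\wX$ with
\[
\emptyset\ne U_i:=\{h_i>0\}\subset\widetilde E_i .
\]
The $U_i$ are pairwise disjoint, and
\begin{equation} \label{EqPrecise}
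g\in G,\quad gU_i\cap U_i\ne\emptyset\quad\Longrightarrow\quad g\in H_i .
\end{equation}
Write $h_i={\rm Re}\,F_i$ with $F_i$ holomorphic.
Since $d^ch_i$ is not exact on $\wX/H_i$, there are $g_i\in H_i$ and real $c_i\ne0$ with
\begin{equation} \label{EqPeriod}
F_i\circ g_i=F_i+\sqrt{-1}\,c_i .
\end{equation}
By Lemma \ref{LemCup}, $d(F_i\circ g)\wedge\theta=0$ for all $i$ and all $g\in G$.
So the field $\cQ$ defined by $F=F_1$ is $G$-invariant, and contains the $F_i$ and the ratios $dF_i/dF_1$.
Let $\pi:\wX\to\Sigma$ be given by Lemma \ref{LemBase}.
Let $\Gamma=G/N$ be the image of $G$ in ${\rm Aut}(\Sigma)$, and $\Gamma_i$ the image of $H_i$.
The $F_i$ descend to $\Sigma$, so $N\subset H_i$ by (\ref{EqPrecise}).

\medskip
{\it Step 1: $\Gamma$ acts properly discontinuously.}
We claim that one of the ratios $q=dF_j/dF_1$ is not constant.
Otherwise $F_j=a_jF_1+b_j$ for $j=2,3$, with $a_j\ne0$.
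If some $a_j$ is not real, take $x\in U_1$.
By (\ref{EqPeriod}), $h_j(g_1^kx)>0$ for a suitable $k\in\ZZ$, so $U_j$ meets $U_1$.
If both $a_j$ are real, then $U_1,U_2,U_3$ are preimages of half-lines under $h_1$, so two of them are nested.
Either case contradicts disjointness, which proves the claim.

Suppose $\gamma_k\in\Gamma$ tend to the identity.
For large $k$, (\ref{EqPrecise}) shows that $\gamma_k$ lies in all three $\Gamma_i$, so it preserves $q$.
Since $q$ is injective on some open subset of $\Sigma$, eventually $\gamma_k=1$.
Thus $\Gamma$ is discrete, which suffices if $\Sigma=\DD$.

If $\Sigma=\CC$, then $g_1$ acts without fixed points by (\ref{EqPeriod}), so it is a non-trivial translation.
An element of $\Gamma$ with linear part of modulus $\ne1$ would have powers conjugating it to arbitrarily short translations.
So $\Gamma$ is a discrete group of Euclidean isometries, and again acts properly discontinuously.

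Put $S=\Sigma/\Gamma$, and let $\Phi:X\to S$ be induced by $\pi$.

\medskip
{\it Step 2: the group $\Gamma$.}
Let $E$ be the end below $\widetilde E_1$.
Extend $\max(h_E,0)$ by zero from $E$ to a continuous function on $X$.
Its pull-back to $\wX$ is $\sup_{g\in G}\max(h_1\circ g,0)$, so it descends to a continuous function on $S$.
If $S$ were compact, $h_1$ would attain a maximum.
So $S$ is not compact.

Let $G'$ be a subgroup of $G$ containing $N$, and suppose some compact subset of $\wX/G'$ has $s+1$ large ends.
Proposition \ref{PropPluri} gives $s$ pluriharmonic functions $h$ on $\wX/G'$ whose forms $d^ch$ have independent period homomorphisms $G'\to\RR$.
By Lemma \ref{LemCup}, each $h$ is the real part of an element of $\cQ$, so these homomorphisms vanish on $N$.
Therefore
\begin{equation} \label{EqHom}
\dim\Hom(G'/N,\RR)\ge s .
\end{equation}
Taking $G'=G$ gives $\dim\Hom(\Gamma,\RR)\ge e-1$.

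Suppose $\Gamma$ were virtually cyclic.
Each $\Gamma_i$ is infinite by (\ref{EqPeriod}), so it would have finite index.
Then $G'=H_1\cap H_2\cap H_3$ would have finite index in $G$.
In $\wX/G'$, the $\widetilde E_i$ would project to three distinct large ends of the compact preimage of $C$.
This contradicts (\ref{EqHom}), since $G'/N$ would be virtually cyclic.
So $\Gamma$ is not virtually cyclic.
A discrete, non-cocompact group of isometries of $\CC$ is virtually cyclic, so $\Sigma=\DD$.

\medskip
{\it Step 3: almost every fiber has finite volume.}
Let $v_1$ be the function on $S_1=\Sigma/\Gamma_1$ that records the volumes of the fibers of $\wX/H_1\to S_1$.
The function $h_1$ descends to $S_1$.
By Fubini's theorem, (\ref{EqStar}) and Proposition \ref{PropHarmonic}(b),
\[
\int_{S_1\cap\{a<h_1<b\}}v_1\,dh_1\wedge d^ch_1
=\int_{(\wX/H_1)\cap\{a<h_1<b\}}|dh_1|^2\le b-a .
\]
So $v_1$ is finite almost everywhere.
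Since $G\to\Gamma$ is onto, $\Phi^{-1}(s)$ is the image of the fiber over any point of $S_1$ above $s$.
Hence almost every fiber of $\Phi$ has finite volume.
By Sard's theorem, almost every $s$ is also a regular value.

\medskip
{\it Step 4: almost every fiber is connected.}
Cover the regular points of $\Phi$ by countably many boxes $B\cong D\times\DD^{m-1}$, in which $\Phi$ is the projection onto a disc $D\subset S$.
Write $B(s)=\{s\}\times\DD^{m-1}$.
Suppose the assertion fails.
Then there are boxes $B,B'$ and a number $V$ for which the following set $Z$ has positive measure: $Z$ consists of the regular values $s\in D\cap D'$ such that $\Phi^{-1}(s)$ has volume at most $V$, and $B(s)$, $B'(s)$ lie in different components of it.
This is a Borel set, since being joined by a path in the regular part of a fiber is an open condition.

Take a density point $s_0\in Z$, and a coordinate $z$ centered at $s_0$ with area form $dA$.
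Add to $\omega$ the pull-back of a compactly supported non-negative form on $S$, so that $\Phi^*dA\le\omega$ over a neighborhood of $s_0$.
The volumes of the fibers do not change.
For large $k$ put $Z_k=Z\cap\{|z|<1/k\}$.
Let $A_s$ be the component of $\Phi^{-1}(s)$ containing $B(s)$, and let $W_k=\bigcup_{s\in Z_k}A_s$.
Define
\[
T_k=\frac1{|Z_k|}\int_{Z_k}[A_s]\,dA(s)=\frac{1_{W_k}}{|Z_k|}\,\Phi^*dA .
\]
The first expression shows that $T_k$ is closed and non-negative, with $\int\tr T_k\le V$.
The second shows that it is bounded, hence in $L^2$, and that $T_k\wedge T_k=0$.

Choose a compact set $Y_k$ with $\tau_k:=\int_{Y_k}\tr T_k>0$ and $\|1_{X\setminus Y_k}\tr T_k\|\le1/k$.
As $X$ has infinite volume, there are densities $f_k^+\le1/k$ whose supports leave every compact set.
Put $f_k^-=\tau_k^{-1}1_{Y_k}\tr T_k$, and let $u_k$ be $\tau_k$ times the potential of this pair of sources.
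Then $\triangle u_k=1_{Y_k}\tr T_k-\tau_kf_k^+$, so Lemma \ref{LemHodge} gives
\[
\|dd^cu_k-T_k\|\to0 .
\]
By Lemma \ref{LemPotential}(c), a subsequence of the $u_k$ converges as distributions to some $u$, and $dd^cu=\lim T_k$.
On compact sets disjoint from $\Phi^{-1}(s_0)$, the $u_k$ are eventually harmonic, so they converge smoothly there.

In any box meeting $\Phi^{-1}(s_0)$ we have $T_k=\sigma_k(z)\,dA$, with $0\le\sigma_k\le|Z_k|^{-1}1_{Z_k}$.
Hence $u-\frac{c}{2\pi}\log|z|$ is pluriharmonic near the fiber in that box, for some $c\in[0,1]$.
By construction $c=1$ in $B$ and $c=0$ in $B'$.
Lemma \ref{LemPotential}(b) and Fatou's lemma give $\int_{\{a<u<b\}}|du|^2\le V(b-a)$.
So Lemma \ref{LemCup} applies to $u$.

It follows that on $\wX$ the closed meromorphic form $\partial u$ equals $f\,dF_1$ with $f\in\cQ$.
So $\partial u=\pi^*\alpha$ for a meromorphic form $\alpha$ on $\Sigma$.
Lift a point of $B(s_0)$ and a point of $B'(s_0)$ to points of $\wX$ with the same image in $\Sigma$.
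The map $\pi$ is a submersion at both points.
Yet $\pi^*\alpha$ has a pole at the first and is holomorphic at the second, a contradiction.
\qed

\noindent\underline{\sl Proof of Theorem \ref{ThmFree}} \;
We return to the original $K$.
The bound on $b^1$ is Proposition \ref{PropPluri}.
The bound on $b^{1,0}$ follows, since the holomorphic form $2\partial h$ is cohomologous to $\sqrt{-1}\,d^ch$.

If $\tilde e\ge3$, take $\Gamma$ from Theorem \ref{ThmFibration}.
A non-cocompact Fuchsian group is a free product of cyclic groups.
Since $\dim\Hom(\Gamma,\RR)\ge e-1$, at least $e-1$ of the factors are infinite, and we project onto their free product.

The only other non-trivial case is $e=\tilde e=2$.
Take a core $C$ with two large ends $E_1,E_2$; then $H_{E_1}=H_{E_2}=G$.
The connected sets $K\setminus E_1\supset E_2$ and $C\cup E_1$ therefore have connected preimages in the universal cover.
They cover $K$ and intersect in $C$.
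By the Mayer--Vietoris sequence, the preimage of $C$ is connected.
So $G$ is a quotient of $\pi_1(C)$, and is finitely generated.
As $b^1(K)\ge1$, it maps onto $\ZZ$.
\qed

\section{Examples} \label{SecExamples}

{\bf Example 1: the numerical bounds.}
Remove $l$ open discs and $e-l$ points from a sphere, make the punctures cylindrical ends, and take the product with $\PP^{m-1}$.
The fundamental group is free of rank exactly $e-1$.
Also, $\tilde e\ge3$ cannot be weakened to $\tilde e\ge2$ in Theorem \ref{ThmFibration}: Cousin's two-ended covering of an abelian variety has no non-constant holomorphic function (see \cite{NR3}).

\medskip
{\bf Example 2: ends of finite volume cannot be counted.}
Remove finitely many interior points $p_j$ from the closed unit ball of $\CC^m$.
Add $\epsilon\,dd^c(-\zeta_j\log(-\log|z-p_j|))$ to the Euclidean form, where $\zeta_j$ is a cutoff equal to $1$ near $p_j$ and $\epsilon$ is small.
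The result satisfies $(*)$, has as many ends as we like, and is simply connected with strongly pseudoconvex boundary.

In fact Proposition \ref{PropIntro} has a converse.
Let $\partial K=\emptyset$, and let a pluriharmonic function $h$ have non-zero flux through an end $E$ of finite volume.
Then $\int_E|dh|^2=\infty$, since otherwise $\Fl_E(h)=-\lim_r\int\chi_E\langle dh,d\chi_r\rangle=0$.
So $E$ has infinite volume for the complete K\"ahler metric $\omega+dh\wedge d^ch$.

\medskip
{\bf Example 3: no compact fibers.}
Give $P=\CC\setminus\{0,1\}$ a metric with three cylindrical ends, and take a locally finite cover of $P$ by closed discs $D_j$.
By Edlund \cite{Ed}, every closed subset of $\CC$ carries a continuous function whose graph is complete pluripolar in $\CC^2$.
Let $Z_j$ be such graphs over the $D_j$, translated in the second variable so as to be disjoint.
By Col\c{t}oiu \cite{Co}, a closed complete pluripolar set in $\CC^2$ is the polar set of a plurisubharmonic function that is smooth elsewhere.
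Let $\psi_j$ be such a function for $Z_j$.

Choose cutoffs $\zeta_j$ equal to $1$ near $Z_j$, with disjoint and locally finite compact supports in $(P\times\CC)\cap\{\psi_j<-1\}$.
For small $\epsilon_j>0$, adding $\sum\epsilon_j\,dd^c(-\zeta_j\log(-\psi_j))$ to the product metric gives a complete K\"ahler metric on
\[
X=(P\times\PP^1)\setminus\bigcup_jZ_j .
\]
The three ends of $P$ give $e\ge3$.
Every curve $\{p\}\times\PP^1$ meets some $Z_j$, so $X$ contains no compact curve.
Thus no holomorphic map of $X$ onto a Riemann surface has a compact fiber.

\medskip
{\bf Example 4: the K\"ahler condition is needed.}
This is a variant of the construction of Inoue surfaces.
The polynomial $x^2(x-2)(x-4)+1$ has two real roots $\alpha_1>\alpha_2>2$ and two non-real roots $\beta,\bar\beta$.
Identify $\RR^4$ with $\RR\times\RR\times\CC$ so that its companion matrix $A\in SL_4(\ZZ)$ becomes ${\rm diag}(\alpha_1,\alpha_2,\beta)$.
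Write $z_j=x_j+\sqrt{-1}\,y_j$.
The group $\ZZ^4\rtimes_A\ZZ$ acts freely and properly on $\{(z_1,z_2,w)\in\CC^3:y_1>0\}$, by translations in $(x_1,x_2,w)$ and by this diagonal matrix.

Put $a=\log\alpha_2/\log\alpha_1\in(0,1)$.
The quotient of $\{|y_2|\le y_1^a\}$ is a compact complex threefold with two boundary components.
Their local defining functions $\pm y_2-y_1^a$ are plurisubharmonic, with Levi form of rank one everywhere.
So the boundary is weakly pseudoconvex, disconnected, and nowhere Levi-flat, and Theorem \ref{ThmBoundary} fails for Hermitian manifolds.

\end{document}
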